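\documentclass[12pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\one}{{\mathbf 1}}

\title{Prescribing longest chains and the optimal approximation of Euclidean distance by planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How closely can the shortest-path distance of an unweighted planar graph follow the Euclidean distance $d$? Pach and Tardos recently achieved an additive error of $o(d^{5/6})$. We show that the optimal error has order $\log d$. The construction rests on a statement about point sets: for every concave, positively homogeneous function $g$ with $0\le g(x,y)\le\min(x,y)$, there is a subset of $\ZZ^2$ whose longest increasing chain in every $x\times y$ rectangle has $g(x,y)+O(\log(x+y))$ elements.

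We deduce that one can delete edges from the square grid $\sqrt2\,\ZZ^2$ so that any two vertices at Euclidean distance $d$ are at graph distance $d+O(\log d)$. Every other norm in the plane can also be approximated by a planar graph with logarithmic error. Conversely, extending an argument of Benjamini, we prove that no graph that excludes a fixed minor approximates the Euclidean plane with error $o(\log d)$.
\end{abstract}

\section{Introduction}

Increasing chains in planar point sets have been studied since the work of Erd\H os and Szekeres~\cite{ErS35}. Among $n^2$ random points in a square, the longest chain has about $2n$ elements, with fluctuations of order $n^{1/3}$; see~\cite{BaDJ99}. We consider an inverse problem: can one prescribe the length of the longest chain in all rectangles simultaneously, with much greater precision?

We write $d(p,q)=|p-q|$ for the Euclidean distance, and $|\cdot|_1$, $|\cdot|_\infty$ for the $\ell_1$ and $\ell_\infty$ norms. The relation $p\le q$ between points is meant coordinatewise. All logarithms are to base $2$.

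\begin{definition}
A \emph{chain} is a sequence of points that is strictly increasing in both coordinates. For $S\subseteq\ZZ^2$ and integer points $p\le q$, let $L_S(p,q)$ be the largest number of points in a chain contained in $S\cap([p_1,q_1)\times[p_2,q_2))$.

A \emph{profile} is a concave function $g$ on $[0,\infty)^2$, positively homogeneous of degree $1$, such that $0\le g(x,y)\le\min(x,y)$.
\end{definition}

The conditions on $g$ reflect two obvious properties of $L_S$: it is superadditive, and it does not exceed the shorter side of the rectangle. It turns out that nothing else is needed.

\begin{theorem}\label{chains}
For every profile $g$, there is a set $S\subseteq\ZZ^2$ such that any two distinct integer points $p\le q$ satisfy
$$|L_S(p,q)-g(q-p)|\le 2\log|q-p|_1+2.$$
\end{theorem}

Theorem~\ref{chains} is proved in Sections~\ref{sec2} and~\ref{sec3}. We use it to determine how well the Euclidean distance can be approximated by the distance in a planar graph. Our graphs are connected and unweighted, and $d_H(p,q)$ is the number of edges in a shortest path from $p$ to $q$ in $H$. The \emph{square grid} on $\lambda\ZZ^2$ joins the pairs of points at distance $\lambda$. Our main result is the following.

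\begin{theorem}\label{main}
For every $\lambda\ge\sqrt2$, the square grid on $\lambda\ZZ^2$ has a spanning subgraph $H$ in which any two distinct vertices satisfy
$$|d_H(p,q)-d(p,q)|=O(\log d(p,q)).$$
\end{theorem}

The best previous error term was $o(d(p,q)^{5/6})$, obtained by Pach and Tardos~\cite{PaT26} for $\lambda=3/2$. The range of $\lambda$ cannot be extended, because $(0,0)$ and $(\lambda n,\lambda n)$ are at graph distance at least $2n$. The order of the error cannot be improved either, even in a much larger class of graphs. Given a norm $\|\cdot\|$, a set $X\subseteq\RR^2$ and a graph $G$, define the \emph{error} of a map $x\mapsto\hat x$ from $X$ to $V(G)$ as
$$\sup_{x,y\in X}\big|d_G(\hat x,\hat y)-\|x-y\|\big|.$$

\begin{theorem}\label{lower}
Fix a positive integer $t$ and a norm whose unit circle contains a $C^2$ arc that is not a segment, for instance the Euclidean norm. If $R$ is sufficiently large, then every map from a ball of radius $R$ to a graph with no $K_t$ minor has error at least $(\log R)/30000$.
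\end{theorem}

Here the degrees of the graph may be unbounded, and it may have any number of vertices outside the image of the map. If the vertex set is a lattice, we can map every point to a nearest vertex. Since planar graphs have no $K_5$ minor, Theorem~\ref{main} is tight.

In Section~\ref{sec4}, we show that logarithmic error can be achieved for every norm. After a linear transformation, we may assume that
\begin{equation}\label{auerbach}
|v|_\infty\le\|v\|\le|v|_1\qquad\mbox{for all }v\in\RR^2.
\end{equation}
(Take as a basis two unit vectors that span a parallelogram of maximum area.) The Euclidean norm satisfies~\eqref{auerbach} as it stands.

\begin{theorem}\label{diagonals}
For every norm satisfying~\eqref{auerbach}, one can add some diagonals of unit squares to the square grid on $\ZZ^2$ so that, in the resulting graph $D$, any two distinct vertices satisfy
$$\big|d_D(p,q)-\|p-q\|\big|\le2\log|p-q|_1+2.$$
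\end{theorem}

A square may receive both of its diagonals, but such crossings are easy to remove.

\begin{corollary}\label{plane}
For every norm satisfying~\eqref{auerbach}, there is a crossing-free straight-line graph $H'$ on $\ZZ^2$, with edges of Euclidean length $1$ and $\sqrt2$, in which any two distinct vertices satisfy
$$\big|d_{H'}(p,q)-\|p-q\|\big|\le4\log|p-q|_1+O(1).$$
\end{corollary}

\begin{proof}
For every edge $pq$ of $D$, join $p+q$ to $2p$ and to $2q$. The only integer points left isolated are the centers of the enlarged squares that have no diagonal. Join each of them to one corner of its square. No two edges of the resulting graph $H'$ cross.

Every edge of $H'$ has exactly one endpoint in $2\ZZ^2$, and distinct vertices $2p,2q$ have a common neighbor if and only if $pq$ is an edge of $D$. Indeed, if both diagonals of a square belong to $D$, then its four corners are pairwise adjacent in $D$. Hence, $d_{H'}(2p,2q)=2d_D(p,q)$. As every vertex outside $2\ZZ^2$ has a neighbor in $2\ZZ^2$, the bound follows.
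\end{proof}

A more careful subdivision of $D$, described in Section~\ref{sec5}, gives Theorem~\ref{main}. In Section~\ref{sec6}, we prove Theorem~\ref{lower}, together with the following statement about norms that admit a bounded error. By a \emph{tangent} of a convex curve, we mean the supporting line at a point where this line is unique.

\begin{theorem}\label{polygons}
Consider a norm in the plane.
\begin{enumerate}
\item If the unit circle is an $n$-gon, then the whole plane can be mapped to a planar graph with error $O(\log n)$. For regular $n$-gons, this order of magnitude is optimal.
\item If the unit circle has uncountably many tangents, in particular if it is smooth or strictly convex, then every map from the plane to a graph that excludes some $K_t$ as a minor has infinite error.
\end{enumerate}
\end{theorem}

\smallskip
\textbf{History and related work.}
Pach, Pollack, and Spencer~\cite{PaPS90} constructed, for each $\varepsilon>0$, a graph on $\ZZ^2$ that reproduces large Euclidean distances up to a factor of $1\pm\varepsilon$. They asked whether some graph has bounded additive error. The same question was raised by Erd\H os and by several others; see~\cite{Be13,PaT26}. Burago and Ivanov~\cite{BuI15} achieved bounded error with a non-planar graph whose edges have real lengths. The present paper settles the planar version of the question. About arbitrary unweighted graphs, it shows only that an example with bounded error must contain every finite graph as a minor.
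\smallskip

Radin and Sadun~\cite{RaS96} proved that distances along the edges of the pinwheel tiling are $d+o(d)$. H\"aggstr\"om and Meester~\cite{HaM95} realized every norm asymptotically by stationary random weights on the grid. Cai \emph{et al.}~\cite{CaC26} used a hierarchy of ``highways'' to obtain a weighted square grid with error $O(d^{8/9})$, and the unweighted graph of Pach and Tardos~\cite{PaT26} is a refinement of their construction.

Our construction has no highways. We describe the metric by integer-valued functions that are close to linear forms, and produce new functions by rounding convex combinations of old ones. As in~\cite{BuI15}, the norm is encoded by a Legendre transform. The admissible sequences of Section~\ref{sec2} are related to the known descriptions of planar distances by families of curves that cross at most once, such as Tiskin's seaweeds~\cite{Ti08} and Cossarini's wall systems~\cite{Co20}.
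\smallskip

The plan of the lower bound is due to Benjamini~\cite{Be26}. Assuming that the shortest paths between two ordered families of points cross as their drawing suggests, he derived a Monge inequality, and then a logarithmic lower bound from Schmidt's discrepancy theorem~\cite{Sch72b}. What we add is a proof that the required crossings occur somewhere in every graph with an excluded minor, and the extension to other norms. For the latter, we prove a variant of Schmidt's results~\cite{Sch72a,Sch72b} by his method.
\smallskip

In one respect, the graph in~\cite{PaT26} is better than ours: it never underestimates a distance by more than a constant. Our bound is two-sided, and we leave the following question open.

\begin{problem}
Is there a planar graph $H$ on $\ZZ^2$ such that $d(p,q)-O(1)\le d_H(p,q)\le d(p,q)+O(\log(2+d(p,q)))$ for all $p$ and $q$?
\end{problem}

\section{Admissible sequences}\label{sec2}

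In this section, we describe a class of point sets for which $L_S$ is given by an exact formula (Lemma~\ref{minimax}), and two operations that do not lead out of this class (Lemma~\ref{operations}).

A sequence of numbers $c_0,\dots,c_m$ is a \emph{valley} if $c_j\le\max(c_i,c_k)$ whenever $i<j<k$. Equivalently, for every $c$, the indices $i$ with $c_i\le c$ form an interval. For a function $f$ on $\ZZ^2$, put $f[p,q]:=f(q)-f(p)$. Let $\one:=(1,1)$.

\begin{definition}
A sequence $F=(f_0,\dots,f_m)$ of functions $\ZZ^2\to\ZZ$ is \emph{admissible} if $f_0(x,y)=x$, $f_m(x,y)=y$, and for all integer points $p\le q$, the numbers $f_0[p,q],\dots,f_m[p,q]$ are non-negative and form a valley. The point set associated with $F$ is
$$S(F):=\{r\in\ZZ^2\mid f_i[r,r+\one]=1\mbox{ for every }i\}.$$
\end{definition}

For example, the sequence $(x,0,y)$ is admissible, and its point set is empty.

\begin{lemma}\label{minimax}
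If $F=(f_0,\dots,f_m)$ is admissible and $p\le q$, then
$$L_{S(F)}(p,q)=\min_i f_i[p,q].$$
\end{lemma}

\begin{proof}
Comparing the terms of a valley with its first and last terms, we obtain three facts about every integer point $r$.

(i) $f_i[r,r+(1,0)]$ is non-increasing in $i$.

(ii) $f_i[r,r+(0,1)]$ is non-decreasing in $i$.

(iii) $f_i[r,r+\one]\le1$ for every $i$.

\noindent Fix $p$, and write $L(q)=L_{S(F)}(p,q)$ and $\mu(q)=\min_if_i[p,q]$. If $r^1,\dots,r^l$ is a chain counted by $L(q)$, then
$$p\le r^1\le r^1+\one\le r^2\le\dots\le r^l+\one\le q.$$
Along this sequence, no $f_i$ decreases, and each $f_i$ increases by $1$ from $r^j$ to $r^j+\one$. Thus, $L(q)\le\mu(q)$.

We prove $L(q)\ge\mu(q)$ by induction on $|q-p|_1$. If $q$ and $p$ agree in one coordinate, then $\mu(q)=0$. Otherwise, the points $q'=q-(1,0)$, $q''=q-(0,1)$, and $r=q-\one$ are all at least $p$. If $\mu(q')\ge\mu(q)$, then $L(q)\ge L(q')\ge\mu(q')\ge\mu(q)$, and the same applies to $q''$. So we may assume that there are indices $i$ and $j$ with
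$$f_i[p,q']<\mu(q)\qquad\mbox{and}\qquad f_j[p,q'']<\mu(q).$$
In particular, $f_i[q',q]\ge1$ and $f_j[q'',q]\ge1$.

We claim that $f_k[r,q]\ge1$ for every $k$. For $k\le i$, fact (i) gives $f_k[r,q]\ge f_k[q',q]\ge f_i[q',q]\ge1$. For $k\ge j$, we use (ii) in the same way. For $i<k<j$, the valley property gives
$$f_k[p,r]\le\max(f_i[p,r],f_j[p,r])\le\max(f_i[p,q'],f_j[p,q''])<\mu(q)\le f_k[p,q],$$
which proves the claim. By (iii), we have $f_k[r,q]=1$ for every $k$. Hence, $r\in S(F)$ and $\mu(r)=\mu(q)-1$. Appending $r$ to a longest chain between $p$ and $r$, we get $L(q)\ge L(r)+1\ge\mu(q)$.
\end{proof}

\begin{lemma}\label{operations}
Let $F=(f_0,\dots,f_m)$ be admissible, and let $F'$ be obtained from $F$ in one of the following ways:
\begin{enumerate}
\item deleting a term $f_i$ with $0<i<m$;
\item inserting $f=\lfloor(1-s)f_i+sf_{i+1}\rfloor$ between $f_i$ and $f_{i+1}$, where $0\le s\le1$.
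\end{enumerate}
Then $F'$ is admissible and $S(F)\subseteq S(F')$.
\end{lemma}

\begin{proof}
Part~1 holds because a subsequence of a valley is a valley. For part~2, observe that if the difference $w'-w$ of two real numbers lies in a closed interval with integer endpoints, then so does $\lfloor w'\rfloor-\lfloor w\rfloor$. Therefore, $f[p,q]$ always lies between $f_i[p,q]$ and $f_{i+1}[p,q]$. In particular, it is non-negative for $p\le q$, and it equals $1$ if both of its neighbors do. The new term is at most $c$ if both of its neighbors are at most $c$, and only if at least one of them is. So the sequence remains a valley.
\end{proof}

\section{The construction of the point set--Proof of Theorem~\ref{chains}}\label{sec3}

Fix a profile $g$. We write $g$ as the minimum of the linear forms on a convex curve, and approach this curve from below by cutting off corners of a polygon. Each cut will be imitated by the operations of Lemma~\ref{operations}.

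Identify a point $\xi=(\tau,\sigma)$ of an auxiliary plane with the linear form
$$\xi(x,y):=\frac{\sigma(x+y)+\tau(y-x)}2.$$
The points $(-1,1)$, $(0,0)$, and $(1,1)$ correspond to the forms $x$, $0$, and $y$. The function $u\mapsto g(1-u,1+u)$ on $[-1,1]$ is concave and lies between $0$ and $1-|u|$, so it is continuous. For $\tau\in\RR$, let
$$\varphi(\tau):=\max_{|u|\le1}\big(g(1-u,1+u)-\tau u\big).$$
Then $\varphi$ is convex and $1$-Lipschitz, and $\varphi(\tau)\ge|\tau|$, with equality for $|\tau|\ge1$. By Legendre duality, $g(1-u,1+u)=\inf_\tau(\varphi(\tau)+\tau u)$ for $|u|\le1$. As $\varphi(\tau)=|\tau|$ for $|\tau|\ge1$, the infimum is attained in $[-1,1]$. Denoting by $\Gamma$ the graph of $\varphi$ over $[-1,1]$ and using homogeneity, we obtain
\begin{equation}\label{dual}
g(v)=\min_{\xi\in\Gamma}\xi(v)\qquad\mbox{for all }v\in[0,\infty)^2.
\end{equation}
In this section, a \emph{supporting line} is a supporting line of the graph of $\varphi$ over $\RR$. Its slope is in $[-1,1]$.

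A \emph{labeled polygon} consists of points $\xi_0=(-1,1),\xi_1,\dots,\xi_{2m}=(1,1)$ with non-decreasing abscissas, and of an admissible sequence $(f_0,\dots,f_{2m})$. We call $f_i$ the \emph{label} of $\xi_i$. The points of even index are called \emph{anchors}, and they are required to lie on $\Gamma$. The points of odd index are called \emph{corners}. We require that a corner and an anchor next to it always lie on a common supporting line. Thus, the whole polygon is on or below $\Gamma$. Consecutive points are allowed to coincide.

We say that the label $f$ of $\xi$ has \emph{defect at most $e$} if $0\le\xi(p)-f(p)\le e$ for every $p\in\ZZ^2$. In this case,
\begin{equation}\label{defect}
|f[p,q]-\xi(q-p)|\le e\qquad\mbox{for all }p,q\in\ZZ^2.
\end{equation}
The initial polygon $P_0$ has points $(-1,1),(0,0),(1,1)$ and labels $x,0,y$, all of defect $0$.

\begin{lemma}\label{cut}
Let $\xi,\xi'$ be consecutive anchors of a labeled polygon, let $\zeta$ be the corner between them, and suppose that these three labels have defect at most $e$. Let $\eta$ be a point of $\Gamma$ strictly between $\xi$ and $\xi'$.

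Then we can obtain a new labeled polygon by replacing $\zeta$ with three points $\alpha,\eta,\beta$, whose labels have defect at most $e+2$. The other labels do not change, and the associated point set loses no point.
\end{lemma}

\begin{proof}
Take a supporting line $\ell$ at $\eta$. Let $w$ be the point of the broken line $\xi\zeta\xi'$ with the same abscissa as $\eta$. By symmetry, we may assume that $w$ is on the segment $\xi\zeta$. The points $\xi$ and $\xi'$ are on or above $\ell$, while $w\ne\xi$ is on or below $\ell$. Hence, $\zeta$ is also on or below $\ell$. It follows that $\ell$ contains a point $\alpha$ of the segment $\xi w$ and a point $\beta$ of the segment $\zeta\xi'$. Comparing abscissas, we see that $\eta$ is on the segment $\alpha\beta$. The segments $\xi\alpha$ and $\beta\xi'$ are parts of old sides, so the new polygon meets the geometric requirements.

Each new point has the form $(1-s)\xi^-+s\xi^+$ with $0\le s\le1$, where $\xi^-$ and $\xi^+$ are its neighbors at the time of its insertion. If their labels are $f^-$ and $f^+$, we give it the label $\lfloor(1-s)f^-+sf^+\rfloor$. Its defect exceeds the larger of their defects by at most $1$. In this way, insert $\alpha$ between $\xi$ and $\zeta$, and $\beta$ between $\zeta$ and $\xi'$. Then delete $\zeta$, and insert $\eta$ between $\alpha$ and $\beta$. Lemma~\ref{operations} applies to all four steps.
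\end{proof}

We refer to this operation as a \emph{cut at $\eta$}.

\begin{proof}[Proof of Theorem~\ref{chains}]
For $k\ge1$, obtain $P_k$ from $P_{k-1}$ by making one cut between every two consecutive anchors, at the mean of their abscissas. The anchors of $P_k$ have abscissas $-1+j2^{1-k}$, $0\le j\le2^k$, and all of its labels have defect at most $2k$. Let $S_k$ be the point set associated with the labels of $P_k$. We have $S_0\subseteq S_1\subseteq\cdots$, and we put $S:=\bigcup_kS_k$.

Take distinct integer points $p\le q$, and set $v=q-p$ and $n=|v|_1$. Every corner of $P_k$ is at horizontal distance at most $2^{-k}$ from an anchor next to it. Since all slopes are in $[-1,1]$, the corner is at most $2^{1-k}$ below $\Gamma$. By~\eqref{dual}, every point $\xi_i$ of $P_k$ satisfies $\xi_i(v)\ge g(v)-2^{-k}n$. Now Lemma~\ref{minimax} and~\eqref{defect} yield
$$L_S(p,q)\ge L_{S_k}(p,q)\ge g(v)-2^{-k}n-2k.$$

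On the other hand, some anchor $\xi$ of $P_k$ differs by at most $2^{-k}$, in each coordinate, from a point at which the minimum in~\eqref{dual} is attained. So $\xi(v)\le g(v)+2^{-k}n$. Anchors are never deleted, so the label $f$ of $\xi$ occurs in $P_j$ for every $j\ge k$. If $j$ is large enough, then $S$ and $S_j$ agree in the rectangle spanned by $p$ and $q$, and
$$L_S(p,q)=L_{S_j}(p,q)\le f[p,q]\le g(v)+2^{-k}n+2k.$$
It remains to choose $k=\lfloor\log n\rfloor$.
\end{proof}

For a piecewise linear profile, the process can be stopped.

\begin{lemma}\label{finite}
If a profile $g$ is the minimum of $n$ linear forms, then there is a set $S\subseteq\ZZ^2$ with $|L_S(p,q)-g(q-p)|\le2\lceil\log(2n+2)\rceil$ for all integer points $p\le q$.
\end{lemma}

\begin{proof}
Now $\varphi$ is the maximum of at most $n+1$ affine functions, so $\Gamma$ is a broken line with at most $n+1$ sides. Mark its inner vertices and the midpoints of its sides, altogether at most $2n+1$ points. Start with $P_0$. In each round, between any two consecutive anchors, cut at a median of the marked points lying strictly between them, if there are any. After $k=\lceil\log(2n+2)\rceil$ rounds, all marked points are anchors, and all defects are at most $2k$.

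At this stage, the neighbors of any corner are the midpoint and an endpoint of a side of $\Gamma$. The supporting line at the midpoint is unique, so the corner belongs to this side. Thus, all points $\xi_i$ of the polygon lie on $\Gamma$, and they include the vertices of $\Gamma$. By~\eqref{dual}, $g=\min_i\xi_i$. The statement follows from Lemma~\ref{minimax} and~\eqref{defect}.
\end{proof}

\section{Distances in a grid with diagonals}\label{sec4}

A path that moves up and to the right saves one step at each diagonal it uses. The next lemma shows that no other path does better.

\begin{lemma}\label{king}
Let $D$ be obtained from the square grid on $\ZZ^2$ by adding any set of diagonals of unit squares, in either direction. Let $S$ be the set of points $r$ that are adjacent to $r+\one$. Then, for $p\le q$,
$$d_D(p,q)=|q-p|_1-L_S(p,q).$$
\end{lemma}

\begin{proof}
A monotone path through the diagonals of a longest chain has the stated length. For the opposite inequality, let $z^+$ be the coordinatewise maximum of $z$ and $p$, and put
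$$\Phi(z):=|z^+-p|_1-L_S(p,z^+)\qquad(z\in\ZZ^2).$$
It suffices to show that $\Phi$ changes by at most $1$ along every edge of $D$.

A chain has at most one point in each row and column. Therefore, a unit step up or to the right increases $\Phi$ by $0$ or $1$. This takes care of the grid edges. It also takes care of the diagonals of slope $-1$, along which the change is the difference of two such increments. Finally, consider the edge from $r\in S$ to $r+\one$. If $r\ge p$, then $L_S(p,r+\one)\ge L_S(p,r)+1$, so $\Phi$ increases by $0$ or $1$. Otherwise, $r^+$ and $(r+\one)^+$ differ by at most one unit step, and the conclusion is the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{diagonals}]
By~\eqref{auerbach}, the functions
$$g^+(x,y)=x+y-\|(x,y)\|\qquad\mbox{and}\qquad g^-(x,y)=x+y-\|(-x,y)\|$$
are profiles. Let $S^+$ and $S^-$ be the corresponding sets from Theorem~\ref{chains}. Add to the grid the diagonals from $r$ to $r+\one$ for $r\in S^+$, and the reflections in the $y$-axis of these diagonals for $r\in S^-$. If $p\le q$, then Lemma~\ref{king} gives
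$$d_D(p,q)-\|q-p\|=g^+(q-p)-L_{S^+}(p,q),$$
and Theorem~\ref{chains} applies. If neither $p\le q$ nor $q\le p$, then reflect the picture in the $y$-axis and use $g^-$ and $S^-$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec5}

We first treat $\lambda=\sqrt2$. The idea is to turn the graph $D$ by $45$ degrees, so that its diagonals become horizontal and vertical.

Apply Theorem~\ref{diagonals} to the Euclidean norm, and move $D$ by the similarity $(x,y)\mapsto(2x+2y,2x-2y)$, whose ratio is $2\sqrt2$. We keep the name $D$ for the image. Its vertex set is $\Lambda=\{(2i,2j)\mid i+j\mbox{ is even}\}$, and distinct points $z,z'\in\Lambda$ satisfy
\begin{equation}\label{scaled}
4d_D(z,z')=\sqrt2\,d(z,z')+O(\log d(z,z')).
\end{equation}
The points $(2i,2j)$ with $i+j$ odd are called \emph{centers}. The \emph{cell} of a center $c$ is the square with corners $c\pm(2,0)$ and $c\pm(0,2)$.

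We define a spanning subgraph $H_0$ of the square grid on $\ZZ^2$; see Figure~\ref{fig:roads}. For each $z\in\Lambda$, it contains the translates by $z$ of the two paths
$$(0,0),(1,0),(1,1),(1,2),(2,2)\qquad\mbox{and}\qquad(0,0),(0,-1),(1,-1),(2,-1),(2,-2).$$
We call these translates \emph{roads}. The six inner vertices listed above, together with $(0,0)$ and $(2,0)$, represent the eight cosets of $\Lambda$ in $\ZZ^2$. So every integer point other than the centers and the points of $\Lambda$ is an inner vertex of exactly one road.

If the horizontal diagonal of the cell of $c$ belongs to $D$, join $c$ to $c\pm(1,0)$. If the vertical diagonal belongs to $D$, join $c$ to $c\pm(0,1)$. In either case, call $c$ \emph{active}. Attach every inactive center by a single grid edge.

\begin{figure}[!htbp]
\centering
\begin{tikzpicture}[scale=0.75]
\clip (-2.5,-2.5) rectangle (6.5,4.5);
\foreach \i in {-2,...,3} {\foreach \j in {-2,...,3} {
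\begin{scope}[shift={(2*\i+2*\j,2*\i-2*\j)}]
\draw[very thick] (0,0)--(1,0)--(1,2)--(2,2);
\draw[very thick] (0,0)--(0,-1)--(2,-1)--(2,-2);
\draw[dashed] (1,0)--(3,0);
\draw[dashed] (2,-1)--(2,1);
\fill (0,0) circle (4pt);
\draw[fill=white] (2,0) circle (4pt);
\end{scope}}}
\node at (0.4,0.4) {$z$};
\node at (2.4,2.4) {$z'$};
\node at (2.4,0.4) {$c$};
\node at (0.4,2.4) {$c'$};
\end{tikzpicture}
\caption{The points of $\Lambda$ (black), the centers (white), the roads (solid), and the edges whose presence depends on $D$ (dashed).}\label{fig:roads}
\end{figure}

\begin{lemma}\label{roads}
For all $p,q\in\Lambda$, we have $d_{H_0}(p,q)=4d_D(p,q)$.
\end{lemma}

\begin{proof}
All four grid edges at a point of $\Lambda$ belong to roads. Therefore, the endpoints of every edge of $D$ are connected in $H_0$ by a path of length $4$, which is either a road or a straight path through a center. This gives $d_{H_0}(p,q)\le4d_D(p,q)$.

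For $z\in\Lambda$, put $u(z)=d_D(p,z)$. For an active center $c$, let $T(c)$ be the set of endpoints of the diagonals of $D$ in its cell. Define $u(c)$ as the mean of the largest and the smallest value of $u$ on $T(c)$. Each point of $T(c)$ is adjacent in $D$ to the other three corners of the cell. Consequently,

(i) $|u(c)-u(z)|\le1/2$ for $z\in T(c)$;

(ii) $|u(c)-u(z)|\le1$ for every corner $z$ of the cell of $c$.

\noindent A shortest path from $p$ to $q$ in $H_0$ avoids the inactive centers. Cut it at the points of $\Lambda$ and at the active centers. We show that, between the ends of each piece, $u$ changes by at most a quarter of the length of the piece. This will prove the lemma.

The inner vertices of a piece belong to a single road. The two kinds of roads are interchanged by a rotation through $90$ degrees, so we may assume that this road leads from $z$ to $z'=z+(2,2)$. The possible ends of the piece are $z$, $z'$, $c=z+(2,0)$, and $c'=z+(0,2)$. Here $c$ can occur only if $z\in T(c)$, and $c'$ only if $z'\in T(c')$.

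The pieces between $z$ and $c$, and between $z'$ and $c'$, have length $2$, and (i) applies. All other pieces have length $4$. We have $|u(z)-u(z')|\le1$, and the pairs $z,c'$ and $z',c$ are covered by (ii). It remains to consider the pair $c,c'$. If one of the two cells contains both of its diagonals, then $T(c)$ and $T(c')$ have a common point, $z$ or $z'$, and we apply (i) twice. Otherwise, $u(c)$ and $u(c')$ are the averages of $u$ over the endpoints of two horizontal diagonals. These diagonals differ by the translation $(-2,2)$, which takes each vertex of $D$ to a neighbor. So again $|u(c)-u(c')|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Every vertex of $H_0$ is at graph distance at most $2$ from $\Lambda$. By~\eqref{scaled} and Lemma~\ref{roads},
$$d_{H_0}(p,q)=\sqrt2\,d(p,q)+O(\log(2+d(p,q)))\qquad\mbox{for all }p,q\in\ZZ^2.$$
Enlarging $H_0$ by a factor of $\sqrt2$ proves the theorem for $\lambda=\sqrt2$.

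Now let $\lambda>\sqrt2$. Choose a large even integer $W$, and put $M=\sqrt2\,W/\lambda$, so that $W\ge M+2$. Let $x_i=2\lfloor Mi/2\rfloor$, and move each vertex $(i,j)$ of $H_0$ to $(x_i,x_j)$. Every edge becomes a straight grid path whose length is an even number between $M-2$ and $M+2$. We increase this length to exactly $W$ by replacing some disjoint edges in the middle third of the path with rectangular detours of height at most $M/10$. A detour of height $h$ adds $2h$ to the length. There is room to add any even number up to $\Omega(M^2)$, and we need only $O(M)$. The resulting paths are internally disjoint.

Join every integer point not on these paths to a grid neighbor that is closer to their union in the $\ell_1$ metric. This attaches trees of bounded depth. In the resulting spanning subgraph of the grid, the distances between the vertices of $H_0$ have been multiplied by $W$, while their Euclidean distances have been multiplied by $M$, up to an additive constant. Since $\sqrt2\,W/M=\lambda$, enlarging this graph by a factor of $\lambda$ gives the required graph $H$.
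\end{proof}

\section{Lower bounds--Proofs of Theorems~\ref{lower} and~\ref{polygons}}\label{sec6}

The statements to be proved are invariant under linear transformations. For the lower bounds, we replace~\eqref{auerbach} by the normalization
\begin{equation}\label{john}
|v|\le\|v\|\le\sqrt2\,|v|,
\end{equation}
which can be achieved for every norm in the plane by John's theorem~\cite{Jo48}, and is preserved by rotations. A vector $\xi$ \emph{norms} $v\ne0$ if $\langle\xi,w\rangle\le\|w\|$ for all $w$, with equality for $w=v$. If the norm is differentiable at $v$, then its gradient is the only such vector. By~\eqref{john}, we have $|\xi|\le\sqrt2$ and $\langle\xi,v\rangle\ge|v|$, so the angle between $\xi$ and $v$ is at most $\pi/4$.

The excluded minor is used only in the first lemma.

\begin{lemma}\label{monge}
Let $E\ge1$, $M=15E$, and $N\ge M$. Let $A\subset\{0\}\times[0,N]$ and $B\subset\{N\}\times[-2N,2N]$ be sets in which any two points are at Euclidean distance at least $M$. Assume that, for all $a\in A$ and $b\in B$, the vector $b-a$ is normed by some $\xi=(\xi_1,\xi_2)$ with $\xi_1\ge0$ and $|\xi_2|\le1/2$.

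Suppose that the disk $\{x:|x|\le300tN\}$ has a map of error at most $E$ to a graph $G$ with no $K_t$ minor. Then there is a function $\delta\colon A\times B\to\ZZ$ such that
\begin{enumerate}
\item $\big|\delta(a,b)-\|b-a\|\big|\le E$ for all $a\in A$ and $b\in B$;
\item for any $b,b'\in B$, the difference $\delta(a,b)-\delta(a,b')$ is a monotone function of the height of $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the points $100N(i+j,i-j)$, $1\le i,j\le t$, \emph{sites}. They are the crossing points of $t$ \emph{rising} lines of slope $1$ and $t$ \emph{falling} lines of slope $-1$. We consider only the parts of these lines in the disk. For each site $z$, the function $\delta_z(a,b)=d_G(\widehat{z+a},\widehat{z+b})$ has property~1. It also has property~2, provided that
\begin{equation}\label{mongeineq}
\delta_z(a,b)+\delta_z(a',b')\le\delta_z(a,b')+\delta_z(a',b)
\end{equation}
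whenever $a$ is below $a'$ and $b$ is below $b'$. Assume that, at every site, some quadruple violates~\eqref{mongeineq}. We will find a $K_t$ minor in $G$.

When working at a site $z$, we use coordinates with origin $z$, and let $a,a',b,b'$ denote the violating quadruple. Choose a shortest path $P_z$ from $\hat a$ to $\hat b'$ and a shortest path $Q_z$ from $\hat a'$ to $\hat b$. They are vertex-disjoint, since otherwise exchanging their tails would give~\eqref{mongeineq}.

At each site, erase the two lines inside the square $[-3N,3N]^2$. Add to the rising line the segments from $(-3N,-3N)$ to $a$ and from $b'$ to $(3N,3N)$. Add to the falling line the segments from $(-3N,3N)$ to $a'$ and from $b$ to $(3N,-3N)$. We call the $2t$ modified lines \emph{tracks}; each has a gap at each of its sites. Only two tracks come within distance $10N$ of a given site. In this range, the rising one is contained in
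$$\{x_1\le0,\ x_2\le a_2\}\cup\{x_1\ge N,\ x_2\ge b_2'\},$$
and the falling one in
$$\{x_1\le0,\ x_2\ge a'_2\}\cup\{x_1\ge N,\ x_2\le b_2\}.$$
These two sets are at distance at least $M$. Two points on different tracks that are both farther than $9N$ from all sites are at distance at least $9N$. Hence, any two tracks are at Euclidean distance at least $M$.

Let $U_x$ be the ball of radius $2E$ around $\hat x$ in $G$. To each track, assign a \emph{branch set}: the union of the balls $U_x$ over the points $x$ of the track, together with the paths $P_z$ at its sites if it is rising, or the paths $Q_z$ if it is falling. Branch sets are connected, because $\hat y\in U_x$ whenever $\|x-y\|\le E$, and the paths bridge the gaps.

Let $W_z$ be the ball of radius $7N$ around $\hat z$ in $G$. It contains $P_z$ and $Q_z$, as these paths start within $\sqrt2N+E$ of $\hat z$ and have length at most $\sqrt{20}N+E$. The balls $W_z$ are pairwise disjoint, and $U_x$ can meet $W_z$ only if $|x-z|\le7N+3E<8N$.

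We claim that the branch sets are pairwise disjoint. If $U_x$ meets $U_y$, then $|x-y|\le5E<M$, so $x$ and $y$ are on the same track. The paths $P_z,Q_z$ are all disjoint from each other. The remaining possibility is that one of these paths meets a ball $U_x$ of the other track at the same site. Suppose that $Q_z$ meets $U_x$, where $x$ is on the rising track; the case of $P_z$ is identical. Then $d_G(\hat a',\hat x)+d_G(\hat x,\hat b)\le d_G(\hat a',\hat b)+4E$, whence
\begin{equation}\label{detour}
\|x-a'\|+\|b-x\|\le\|b-a'\|+7E.
\end{equation}
Let $\xi$ norm $b-a'$, as in the hypothesis. Note that $\langle\xi,w\rangle\le\|w\|/2$ for every $w$ with $w_1\le0$. If $x_1\le0$, then
$$\|b-x\|\ge\langle\xi,b-a'\rangle-\langle\xi,x-a'\rangle\ge\|b-a'\|-\|x-a'\|/2,$$
and~\eqref{detour} gives $\|x-a'\|\le14E<M$. If $x_1\ge N$, the same calculation with $w=b-x$ gives $\|b-x\|<M$. Both are impossible, since $a'$ and $b$ lie on the falling track. This proves the claim.

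Each $W_z$ is connected and meets exactly two branch sets. So it contains a path between them whose inner vertices avoid all branch sets. These paths are disjoint, and they connect every rising branch set to every falling one. Thus, $G$ has a $K_{t,t}$ minor. Contracting a perfect matching, we obtain a $K_t$ minor, a contradiction.
\end{proof}

Next, we show that integer-valued functions with monotone differences cannot all be close to linear functions. For $\omega\in\{0,1\}^h$, let $\omega^r$ be obtained from $\omega$ by changing its $r$th digit. A family of real numbers $\theta_\omega$, $\omega\in\{0,1\}^h$, is a \emph{cascade of depth $h$} if the \emph{gaps} $\gamma_r(\omega)=|\theta_\omega-\theta_{\omega^r}|$ are positive and satisfy
$$\gamma_1(\omega)\le1/16\qquad\mbox{and}\qquad\gamma_{r+1}(\omega)\le\gamma_r(\omega)/4\quad(1\le r<h).$$

\begin{lemma}\label{schmidt}
Let $(\theta_\omega)$ be a cascade of depth $h$, let $E\ge1$, and let $n$ be a power of $4$ with $n\gamma_h(\omega)\ge4E$ for all $\omega$. Suppose that the functions $f_\omega\colon\{0,\dots,n-1\}\to\ZZ$ have the form
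$$f_\omega(i)=c_\omega-\theta_\omega i+e_\omega(i),\qquad|e_\omega(i)|\le E,$$
and that the difference of any two of them is monotone. Then $E\ge h/1024$.
\end{lemma}

\begin{proof}
For an interval $J$ of integers, let $m_\omega(J)$ be the maximum of $e_\omega$ on $J$. If $l\le n$ is a power of $4$, split the domain into consecutive blocks of length $l$, and let $\mu_\omega(l)$ be the average of $m_\omega$ over these blocks. This quantity is non-decreasing in $l$ and lies in $[-E,E]$.

Fix a pair $\omega$, $\omega'=\omega^r$ with gap $\gamma$. Its \emph{scale} is the largest power of $4$, denoted by $l$, with $l\gamma\le1/16$. We have $l\ge1$, $l\gamma>1/64$, and $4l\le n$. We claim that
\begin{equation}\label{gain}
\big(\mu_\omega(4l)-\mu_\omega(l)\big)+\big(\mu_{\omega'}(4l)-\mu_{\omega'}(l)\big)\ge\frac1{256}.
\end{equation}
The function $f_\omega-f_{\omega'}$ is monotone and integer-valued, and its total change is at most $\gamma n+4E\le2\gamma n\le n/(8l)$. So it is constant on at least half of the $n/(4l)$ blocks of length $4l$. Let $J$ be such a block, with consecutive quarters $J_1,\dots,J_4$. On $J$, the function $e_\omega-e_{\omega'}$ is linear with slope $\pm\gamma$. The number $m_\omega(J_s)-m_{\omega'}(J_s)$ lies between its minimum and its maximum on $J_s$. Applying this for $s=1$ and $s=4$, we get
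$$|m_\omega(J_1)-m_\omega(J_4)|+|m_{\omega'}(J_1)-m_{\omega'}(J_4)|\ge2l\gamma>\frac1{32}.$$
On the other hand, every block $J$ of length $4l$ satisfies
$$m_\omega(J)-\frac14\sum_{s=1}^4m_\omega(J_s)\ge\frac14|m_\omega(J_1)-m_\omega(J_4)|,$$
and likewise for $\omega'$. Averaging over all blocks proves~\eqref{gain}.

Add up~\eqref{gain} over the $h2^{h-1}$ unordered pairs $\{\omega,\omega^r\}$. By the definition of a cascade, the $h$ pairs containing a fixed $\omega$ have distinct scales. So the terms involving $\omega$ contribute at most $\mu_\omega(n)-\mu_\omega(1)\le2E$. We conclude that $h2^{h-1}/256\le2^h\cdot2E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Assume~\eqref{john}. Choose an inner point of the given arc at which the curvature is not zero, and rotate the plane so that the gradient of the norm at this point is $(\rho,0)$ with $\rho>0$. The point is then a positive multiple of $(1,s_0)$, where $|s_0|\le1$. The function $\psi(s)=\|(1,s)\|$ is $C^2$ near $s_0$, with $\psi'(s_0)=0$ and $\psi''(s_0)>0$. Set
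$$h=\left\lfloor\frac{\log R}{13}\right\rfloor,\qquad E=\frac h{2000},\qquad M=15E,\qquad n=4^{2h},\qquad N=(nM)^3.$$
All estimates below are meant for sufficiently large $R$. We have $E\ge(\log R)/30000$. Suppose that the ball of radius $R$ around the origin has a map of error at most $E$ to a graph with no $K_t$ minor. Since $N=2^{12h}M^3$, this ball contains the disk of radius $300tN$.

The numbers $\theta_\omega=\sum_{r=1}^h\omega_r4^{-r-1}$ form a cascade of depth $h$. They lie in $[0,1]$, and any two differ by at least $4^{-h-1}$. As $M$ tends to infinity with $R$, there are numbers $s_\omega=s_0+o(1)$ with $\psi'(s_\omega)=\theta_\omega/M$. Let
$$a_i=(0,iM)\quad(0\le i<n)\qquad\mbox{and}\qquad b_\omega=(N,Ns_\omega).$$
Since $\psi''$ is bounded near $s_0$, the distances between the points $b_\omega$ are $\Omega(N4^{-h}/M)$, which exceeds $M$. The slopes of the vectors $b_\omega-a_i$ tend uniformly to $s_0$, so the vectors norming them tend to $(\rho,0)$. Thus, Lemma~\ref{monge} applies to $A=\{a_i\}$ and $B=\{b_\omega\}$, and provides a function $\delta$. By Taylor's formula,
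\begin{equation}\label{taylor}
\|b_\omega-a_i\|=N\psi(s_\omega-iM/N)=\|b_\omega\|-\theta_\omega i+o(1),
\end{equation}
as the remainder is $O((nM)^2/N)$. Moreover, $n\gamma_h(\omega)=4^{h-1}\ge4(E+1)$. Hence, the functions $f_\omega(i)=\delta(a_i,b_\omega)$ satisfy the conditions of Lemma~\ref{schmidt} with $E+1$ in place of $E$. We obtain $h/2000+1\ge h/1024$, which is false for large $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{polygons}]
If the unit circle is an $n$-gon, normalized as in~\eqref{auerbach}, then each of the profiles $g^+$ and $g^-$ in Section~\ref{sec4} is the minimum of $n$ linear forms. Use Lemma~\ref{finite} in place of Theorem~\ref{chains} in the proofs of Theorem~\ref{diagonals} and Corollary~\ref{plane}, and map every point of the plane to a nearest integer point. The error is $O(\log n)$. For a regular $n$-gon inscribed in the Euclidean unit circle, we have $|v|\le\|v\|\le|v|/\cos(\pi/n)$. In a disk of radius $n^2$, the two metrics therefore differ by $O(1)$, and Theorem~\ref{lower} for the Euclidean norm shows that the error is $\Omega(\log n)$. This proves part~1.

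For part~2, assume~\eqref{john}, and suppose that there is a map of error at most $E$, where $1\le E<\infty$. Let $M=15E$, and fix an integer $h>1024(E+1)$. The set of gradients of the norm is uncountable, so it has a nonempty subset $\Xi$ without isolated points. Rotate the plane so that $\Xi$ contains a vector $(\rho,0)$ with $\rho>0$, and put $\psi(s)=\|(1,s)\|$. Intersecting $\Xi$ with a small open neighborhood of $(\rho,0)$, we may assume that every $\xi\in\Xi$ satisfies $\xi_1>0$ and $M|\xi_2|<1/32$, and is the gradient at a point $(1,s)$ with $|s|<2$. Then $\xi_2=\psi'(s)$ is the slope, and $\xi_1$ the intercept, of a tangent to the graph of $\psi$. A convex function has at most one tangent of each slope, so $\xi_2$ determines $\xi$. Consequently, $\Theta=\{M\xi_2\mid\xi\in\Xi\}$ is a subset of $(-1/32,1/32)$ without isolated points.

The set $\Theta$ contains a cascade of depth $h$ with distinct members, in which all inequalities are strict. Indeed, to increase the depth by one, put $\theta_{\omega0}=\theta_\omega$, and choose $\theta_{\omega1}\in\Theta\setminus\{\theta_\omega\}$ sufficiently close to $\theta_\omega$. Fix such a cascade, numbers $s_\omega\in(-2,2)$ with $M\psi'(s_\omega)=\theta_\omega$, and a power $n$ of $4$ with $n\gamma_h(\omega)\ge4(E+1)$ for all $\omega$.

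Define $a_i$ and $b_\omega$ as in the previous proof, and let $N$ alone tend to infinity. The distances between the points $b_\omega$ tend to infinity. The vectors norming $b_\omega-a_i$ tend to the gradient at $(1,s_\omega)$, because each of their limit points norms $(1,s_\omega)$. Finally,~\eqref{taylor} holds by the differentiability of $\psi$ at $s_\omega$. For large $N$, Lemmas~\ref{monge} and~\ref{schmidt} give $E+1\ge h/1024$, contrary to the choice of $h$.
\end{proof}

\end{document}
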